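\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theoalph}{Theorem}
\newtheorem{propalph}[theoalph]{Proposition}
\newtheorem{coroalph}[theoalph]{Corollary}
\newtheorem*{mainlemma}{Main Lemma}

\newcommand{\partn}[1]{{\smallskip \noindent \textbf{#1.}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\chiinf}{\chi_{\inf}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Asymptotic expansion and closest approaches]{Asymptotic expansion and closest approaches to critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

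\begin{abstract}
Along every orbit in the Julia set of an arbitrary rational map, the derivative grows at least at the rate of the smallest Lyapunov exponent of an invariant measure, once a single factor is discarded for each critical point: the one at the closest approach.
A qualitative form of this estimate holds for smooth interval maps.
We deduce that the Topological Collet-Eckmann condition is equivalent to the Collet-Eckmann condition with these factors discarded, and that for a real map with real critical points it holds on the interval exactly when it holds on the sphere.
We also show that almost every point of a Julia set other than the sphere has zero Lyapunov exponent, and that a point that is not precritical can have exponent~$-\infty$.
\end{abstract}

\maketitle

\section{Introduction}

The asymptotic expansion of a rational map or of a smooth interval map~$f$ is the number
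$$ \chiinf(f) := \inf \left\{ \int \ln |Df| \, d\mu : \mu \text{ invariant probability measure on } J(f) \right\}. $$
Its positivity is equivalent to the Topological Collet-Eckmann (TCE) condition, and to most other notions of strong non-uniform hyperbolicity, see~\cite{PRS03,Riv20}.

For maps with one critical point, expansion is governed by the orbit of that point.
The condition $\chiinf(f) > 0$ is equivalent to the Collet-Eckmann condition~\cite{NS98,Prz00}, and in the absence of attracting cycles the lower Lyapunov exponent of the critical value is never negative~\cite{NS98,LPS16}.
Both statements fail for maps with several critical points, see~\cite[Appendix~C]{PRS03} and~\cite{LPS16}.
Moreover, Rivera-Letelier showed in~\cite{Riv12} that a real polynomial with real critical points can have different asymptotic expansions on the line and in the plane.

In this paper we extend the theory for one critical point to any number of them.
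The only correction needed is to discard the closest approach of an orbit to each critical point.

\subsection{The reduced derivative}
By a \emph{one-dimensional map} we mean one of the following.
\begin{itemize}
\item A complex rational map of degree at least~$2$. In this case distances and derivatives are spherical.
\item A smooth non-injective self-map of a compact interval, with finitely many critical points, all of finite order, that is topologically exact on its Julia set. That is, $J(f)$ has more than one point, and each nonempty open subset of $J(f)$ is mapped onto $J(f)$ by an iterate.
\end{itemize}
Let~$\cC$ be the set of critical points in~$J(f)$, and let~$\ell_c \ge 2$ be the order of~$f$ at $c \in \cC$.
Fix pairwise disjoint closed balls centered at the points of~$\cC$.
Given $x \in J(f)$ and $n \ge 1$, consider the product
$$ |Df^n(x)| = \prod_{j = 0}^{n - 1} |Df(f^j(x))|. $$
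For each $c \in \cC$ whose ball is visited by $x, \ldots, f^{n-1}(x)$, remove the factor corresponding to the first of these points that is closest to~$c$.
What remains is the \emph{reduced derivative} $D_* f^n(x)$.
A different choice of balls changes it by a bounded factor.

\begin{theoalph}
\label{t:reduced}
For a one-dimensional map~$f$, put
$$ \chi_*(f) := \liminf_{n \to +\infty} \frac1n \ln \inf_{x \in J(f)} D_* f^n(x). $$
Then $0 \le \chi_*(f) \le \chiinf(f)$, and $\chi_*(f) > 0$ whenever $\chiinf(f) > 0$.
If~$f$ is a rational map, then $\chi_*(f) = \chiinf(f)$.
\end{theoalph}

Thus, for every rational map and every $\chi < \chiinf(f)$ there is~$C$ such that for all $x \in J(f)$ and $n \ge 1$,
\begin{equation}
\label{e:main}
|Df^n(x)| \ge C^{-1} e^{\chi n} \prod_{c \in \cC} \min_{0 \le j < n} \dist(f^j(x), c)^{\ell_c - 1}.
\end{equation}
Parabolic points, Cremer points, rotation domains, critical relations and infinite renormalization are all allowed.
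For interval maps we do not claim that $\chi_*(f) = \chiinf(f)$.

A lemma of Denker, Przytycki and Urba\'nski~\cite{DPU96} amounts to the inequality $\chi_*(f) > - \infty$.
Theorem~\ref{t:reduced} gives the optimal constant in that lemma.
For maps with one critical point and~$\chi < 0$, estimates of the type~\eqref{e:main} are due to Levin, Przytycki and Shen~\cite{LPS16}.

\subsection{The TCE condition in terms of critical orbits}
For $c \in \cC$, the number $D_* f^{n}(c)$ is the derivative $|Df^{n-1}(f(c))|$ with the closest approach to each of the \emph{other} critical points discarded.
We say that~$f$ has \emph{no parabolic cycles} with the usual meaning if~$f$ is rational.
For a topologically exact interval map we mean that all periodic points are hyperbolic repelling.

\begin{theoalph}
\label{t:characterization}
Let~$f$ be a rational map, or an interval map as above whose Julia set is the whole interval.
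Then the following properties are equivalent.
\begin{enumerate}[1.]
\item $\chiinf(f) > 0$.
\item $f$ has no parabolic cycles, and for every $c \in \cC$,
$$ \liminf_{n \to +\infty} \frac1n \ln D_* f^n(c) > 0. $$
\item $f$ has no parabolic cycles, and there are $M \ge 1$ and $\chi > 0$ such that for every $c \in \cC$ and every large~$n$, the product $\prod_{j<n} |Df(f^j(c))|$ with its~$M$ smallest factors discarded is at least~$e^{\chi n}$.
\end{enumerate}
\end{theoalph}

If~$\cC$ is a single point, then property~2 is the Collet-Eckmann condition.
In general it is a version of this condition that is invariant under topological conjugacy, because the TCE condition is.
Previous conditions on the derivatives along critical orbits were either sufficient but not necessary for TCE~\cite{GS98,PR98}, or equivalent to it only under a slow recurrence hypothesis, see~\cite{Li16}.
In particular, Mihalache~\cite{Mih08} showed that asking for the Collet-Eckmann condition only at the recurrent critical points does not give a characterization, and he disproved the conjecture of \'Swi\c{a}tek that this requirement is topologically invariant.

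\subsection{Real versus complex asymptotic expansion}
The real and complex asymptotic expansions need not be equal~\cite[Proposition~C]{Riv12}.
They do vanish together.

\begin{coroalph}
\label{c:real complex}
Let~$R$ be a rational map with real coefficients, of degree at least~$2$ and with no parabolic cycles.
Let~$f$ be an interval map as above that coincides with~$R$ on a neighborhood of~$J(f)$, and suppose that every critical point of~$R$ in~$J(R)$ belongs to~$J(f)$.
Then $\chiinf(R) > 0$ if and only if $\chiinf(f) > 0$.
\end{coroalph}

For instance, let~$P$ be a real polynomial that restricts to a topologically exact map of an interval containing all of its critical points.
By Corollary~\ref{c:real complex} and~\cite{GS98,PRS03,Riv20}, this interval map has an exponentially mixing absolutely continuous invariant measure if and only if the basin of infinity of~$P$ is a H\"older domain.

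\subsection{Lyapunov exponents of individual orbits}

\begin{theoalph}
\label{t:almost every}
For every rational map~$f$ of degree at least~$2$, Lebesgue almost every $x \in J(f)$ satisfies
$$ \liminf_{n \to +\infty} \frac1n \ln |Df^n(x)| \ge \chiinf(f) \ge 0. $$
If~$J(f)$ is not the whole sphere, then $\frac1n \ln |Df^n(x)| \to 0$ for almost every $x \in J(f)$.
\end{theoalph}

The last assertion was proved in~\cite{LPS16} for polynomials with one critical point.
The upper bound it contains is also proved there, for any number of critical points.
Our contribution is the lower bound.

Przytycki asked in~\cite[\S5]{Prz18} whether a point of the Julia set that is not precritical can have exponent~$- \infty$, which is impossible when~$\cC$ is a single point.
The answer is yes.
So the closest approaches cannot be kept in Theorem~\ref{t:reduced}, even along a subsequence of times.

\begin{propalph}
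\label{p:minus infinity}
There are a cubic polynomial~$f$ and a point $x \in J(f)$ whose orbit contains no critical point, such that $\frac1n \ln |Df^n(x)| \to - \infty$.
\end{propalph}

\subsection{Organization}
In~\S\ref{s:cycles} we state the Main Lemma, which bounds from below the derivative along certain closed pseudo-orbits, and we deduce Theorem~\ref{t:reduced} from it.
The deduction removes cycles from an orbit segment, which is a classical device.
The new point is the order of removal: we work outward from the critical points, at speeds dictated by escape times.
In~\S\ref{s:one step} we state estimates for one iterate, which are proved in Appendix~\ref{s:appendix}.
The Main Lemma is proved in~\S\ref{s:main lemma}.
Its first step is related to the backward contraction property of~\cite{Riv07} and to the telescoping argument of~\cite{LPS16}.

In~\S\ref{s:chains} we show that a small ball cannot be contracted by more than a fixed power.
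This is used in~\S\ref{s:characterization} to prove Theorem~\ref{t:characterization} and Corollary~\ref{c:real complex}.
The last step there follows the counting argument of~\cite{NP98,PR98} and uses the shrinking neighborhoods of~\cite{Prz98}.
Theorem~\ref{t:almost every} and Proposition~\ref{p:minus infinity} are proved in~\S\ref{s:exponents}.

\section{Stages and cycles}
\label{s:cycles}
After introducing some notation, we state the Main Lemma and deduce Theorem~\ref{t:reduced}.

Fix a one-dimensional map~$f$, and put
$$ J := J(f), \quad N := \# \cC, \quad \ell := \max \left( \{2\} \cup \{ \ell_c : c \in \cC \} \right), \quad d(x) := \dist(x, \cC). $$
Let $\Lambda \ge 2$ be an upper bound for~$|Df|$.
We write $x_j$ for $f^j(x)$ when no confusion can arise.
A \emph{pull-back} of a set~$E$ by~$f^n$ is a connected component of~$f^{-n}(E)$.
The letter~$C$ stands for constants that may change from line to line and do not depend on the orbit or on its length.

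We use two known facts.
\begin{enumerate}[(F1)]
\item We have $\chiinf(f) \ge 0$. See~\cite{Prz93} and~\cite[Appendix~A]{Riv20}.
\item If $\chiinf(f) > 0$, then there are $\chi_1 > 0$ and $\delta > 0$ such that every pull-back by~$f^n$ of a ball of radius~$\delta$ centered in~$J$ has diameter at most $C e^{-\chi_1 n}$. For interval maps this is~\cite[Theorem~B]{Riv12}. For rational maps~$\chi_1$ can be any number in $(0, \chiinf(f))$, see~\cite[Main Theorem]{PRS03}.
\end{enumerate}
If $\chiinf(f) > 0$, fix such~$\chi_1$ and~$\delta$.
Fix a small $\delta_0 < \diam J$, with $\delta_0 < \delta/2$ if~(F2) applies.
We require that the balls $B(c, 10\delta_0)$, for $c \in \cC$, lie in those used to define the reduced derivative, and that on each of them~$f$ has its local normal form.
In particular, for some $A_0 \ge 1$,
\begin{equation}
\label{e:nonflat}
A_0^{-1} \dist(y,c)^{\ell_c - 1} \le |Df(y)| \le A_0 \dist(y, c)^{\ell_c - 1} \text{ for } y \in B(c, 10\delta_0).
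\end{equation}

The \emph{escape time}~$T(E)$ of a set~$E$ is the least $m \ge 0$ such that $\diam f^m(E) > \delta_0$, or~$+\infty$ if there is no such~$m$.
It does not increase when~$E$ is enlarged, and it has the following properties.
\begin{enumerate}[(E1)]
\item If $\diam E \le \delta_0$ and $f(E) \subset E'$, then $T(E) \ge T(E') + 1$.
\item For each $r > 0$ the number $T_r := \sup_{x \in J} T(B(x,r))$ is finite. This follows from exactness and the compactness of~$J$.
\item $\Lambda^{T(E)} \diam E > \delta_0$ whenever $T(E)$ is finite.
\item If $\chiinf(f) > 0$, then $r \le C \exp(- \chi_1 T(B(x,r)))$ for $x \in J$ and $r \le \delta_0$. This follows from~(F2).
\end{enumerate}

The next lemma is from~\cite{Prz93}. We include its short proof.

\begin{lemm}
\label{l:returns}
There is $b > 0$ such that, if $c \in \cC$, $p \ge 1$, and both~$x$ and~$f^p(x)$ are in $B(c,r)$, then $p \ge b \ln (1/r)$.
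Hence, for $r < 1$,
\begin{equation}
\label{e:visits}
\# \{ 0 \le j < n : d(x_j) < r \} \le N \left( 1 + \frac{n}{b \ln(1/r)} \right).
\end{equation}
\end{lemm}
\begin{proof}
We may assume $8r \le \delta_0$.
For $1 \le j \le p$ the set $f^j(B(c,4r))$ has diameter at most $C \Lambda^p r^2$.
If $C\Lambda^p r \le 1$, then~$f^p$ maps $B(c, 4r)$ into itself and $T(B(c,4r)) = + \infty$, contrary to~(E2).
So $C \Lambda^p r > 1$.
\end{proof}

Assume for the moment that $N \ge 1$.
A \emph{stage} is a family $\rho = (\rho_c)_{c \in \cC}$ of integer powers of~$2$ such that
\begin{equation}
\label{e:stage}
\max_{c \in \cC} T(B(c, 4\rho_c)) \le \tau := \min_{c \in \cC} T(B(c, 2\rho_c)).
\end{equation}
We call~$\tau$ the \emph{level} of the stage, and we put $V_c := B(c, \rho_c)$ and $V := \bigcup_c V_c$.
By~(E2), the radii tend to~$0$ uniformly as $\tau \to + \infty$.
By~(E3),
\begin{equation}
\label{e:radius lower}
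\rho_c \ge \delta_0 \Lambda^{-\tau}/8.
\end{equation}
There are stages of arbitrarily high level: given a large~$m$, let~$\rho_c$ be the largest power of~$2$ with $T(B(c, 2\rho_c)) \ge m$.
A \emph{successor} of a stage is obtained by doubling one radius~$\rho_c$ for which the maximum in~\eqref{e:stage} is attained.
It is again a stage, and its level is that maximum.

A \emph{piece from~$c$ to~$c'$}, at a given stage, is a pair $(y,q)$ with $y \in J \cap V_c$ and $q \ge 1$, such that $y_q \in V_{c'}$ and $y_j \notin V$ for $1 \le j < q$.
Its \emph{length} is~$q$ and its \emph{weight} is
$$ \rho_c^{\ell_c - 1} |Df^{q-1}(y_1)|. $$
A \emph{cycle} consists of distinct points $c_i \in \cC$, indexed by $i \in \mathbb{Z}/m\mathbb{Z}$ for some $m \ge 1$, and for each~$i$ a piece $(y^i, q_i)$ from~$c_i$ to~$c_{i+1}$.
The length of a cycle is the sum of the lengths of its pieces, and its weight is the product of their weights.

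\begin{mainlemma}
Let~$\chi$ be a real number satisfying one of the following conditions.
\begin{enumerate}[(i)]
\item $\chi < 0$.
\item $f$ is rational, $\chiinf(f) > 0$, and $0 < \chi < \chi_1$.
\item $\chiinf(f) > 0$, and $\chi > 0$ is sufficiently small.
\end{enumerate}
Then there is~$\tau_0$ such that, at every stage of level at least~$\tau_0$, every cycle of length~$p$ has weight at least~$e^{\chi p}$.
\end{mainlemma}

\begin{proof}[Proof of Theorem~\ref{t:reduced} assuming the Main Lemma]
Let~$\mu$ be an ergodic measure on~$J$.
By~(F1) the function $\ln |Df|$ is $\mu$-integrable, so for $\mu$-almost every~$x$ we have $\max_{j<n} \bigl| \ln |Df(x_j)| \bigr| = o(n)$.
Birkhoff's theorem then gives $\chi_*(f) \le \int \ln |Df| \, d\mu$.
Thus $\chi_*(f) \le \chiinf(f)$.

It remains to prove that $\chi_*(f) \ge \chi$ for each $\chi < \chiinf(f)$ as in the Main Lemma.
For rational maps with $\chiinf(f) > 0$, we then let~$\chi_1$ tend to~$\chiinf(f)$.
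Note first that for every $r > 0$ there is~$C_r$ such that
\begin{equation}
\label{e:away}
|Df^q(y)| \ge C_r^{-1} e^{\chi q} \text{ whenever } y \in J \text{ and } d(y_j) \ge r \text{ for } 0 \le j < q.
\end{equation}
Otherwise, a limit of the empirical measures of such orbit segments would be an invariant measure of exponent at most~$\chi$.
This settles the case $N = 0$, so assume $N \ge 1$.

Let~$\tau_0$ be large, and fix $x \in J$ and $n \ge 1$.
Start from a stage of level at least~$\tau_0$ at which each~$\rho_c$ is smaller than all the nonzero numbers $\dist(x_j, c)$, $0 \le j < n$.
Pass to successors for as long as the level stays at least~$\tau_0$, and let~$\rho^*$ be the last stage reached.
At~$\rho^*$ the maximum in~\eqref{e:stage} is less than~$\tau_0$, so $\rho_c^* \ge \delta_0 \Lambda^{-\tau_0}/8$ by~(E3).

\partn{1}
As we go through these stages we remove indices from the set $P := \{0, \ldots, n-1\}$, maintaining the following property.
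\begin{enumerate}
\item[($*$)] If $i < i'$ are consecutive elements of~$P$, then either $i' = i+1$, or the points $x_{i+1}$ and~$x_{i'}$ lie in the same ball~$V_c$.
\end{enumerate}
The balls only grow, so passing to a successor preserves~($*$).
Call $j \in P$ a \emph{visit} if $x_j \in V$.
Suppose that at the current stage there are two visits $s < t$ to the same ball.
Choose them with $t - s$ minimal, and remove $P \cap [s,t)$ from~$P$.
This preserves~($*$).

The removed indices form a cycle.
Indeed, by minimality the visits in $P \cap [s,t)$ are to distinct balls.
Let~$j$ be one of them and let~$j'$ be the next visit.
By~($*$), the elements of $P \cap [j, j')$ are consecutive integers $j, \ldots, j+q-1$, and $x_{j+q}$ lies in the same ball as~$x_{j'}$.
So $(x_j, q)$ is a piece.

We repeat this until each ball has at most one visit, and only then pass to the next stage.
Let~$\cR$ be the set of all indices removed during the process.
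For $j \in \cR$ put $g_j := \rho_c^{\ell_c - 1}$ if $x_j$ was in~$V_c$ at the stage~$\rho$ at which~$j$ was removed, and put $g_j := |Df(x_j)|$ if it was not in~$V$.
By the Main Lemma,
\begin{equation}
\label{e:removed}
\prod_{j \in \cR} g_j \ge e^{\chi \# \cR}.
\end{equation}

\partn{2}
For $c \in \cC$ put $I_c := \{ 0 \le j < n : x_j \in B(c, \rho_c^*) \}$.
Suppose $k := \# I_c \ge 1$, and let $d_1 \le \cdots \le d_k$ be the distances from~$c$ to the points~$x_j$ with $j \in I_c$.
As~$c$ is not periodic, only~$d_1$ can vanish.
For $j \in I_c \cap \cR$ put $e_j := \max \{ \dist(x_j, c), \rho_c \}$, where~$\rho$ is the stage at which~$j$ was removed.
Then $e_j \le 1$ and $g_j \le A_0 e_j^{\ell_c - 1}$.

Let $1 \le i < k$, and let~$s$ be the least power of~$2$ greater than~$d_{i+1}$.
It lies between the initial radius at~$c$ and~$\rho_c^*$, so at some stage $\rho_c = s$.
By the end of that stage, at least~$i$ of the $i+1$ indices closest to~$c$ have been removed, each with $e_j \le s$.
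So the $i$-th smallest of the numbers~$e_j$ is at most $2 d_{i+1}$.
Let~$j_c$ be the index discarded for~$c$ in $D_* f^n(x)$, which corresponds to~$d_1$.
With $C_1 := 2^{\ell} A_0^2$, we get from~\eqref{e:nonflat}
\begin{equation}
\label{e:matching}
\prod_{j \in I_c \setminus \{ j_c \}} |Df(x_j)| \ge C_1^{- \# I_c} \prod_{j \in I_c \cap \cR} g_j.
\end{equation}

\partn{3}
At the end, $P$ contains at most~$N$ visits.
By~($*$), its other elements form at most $N+1$ blocks of consecutive integers, and~\eqref{e:away} applies to each block with $r = \delta_0 \Lambda^{-\tau_0}/8$.
For $j \in \cR$ outside all the sets~$I_c$ we have $g_j = |Df(x_j)|$.
If~$I_c$ is empty, then discarding a factor for~$c$ divides the product by at most~$\Lambda$.
Together with~\eqref{e:removed} and~\eqref{e:matching}, this gives
$$ D_* f^n(x) \ge C^{-1} e^{\chi n} C_1^{- \sum_c \# I_c}, $$
where~$C$ depends on~$\tau_0$ but not on~$x$ or~$n$.
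Given $\gamma > 0$, by~\eqref{e:visits} we can take~$\tau_0$ so large that $C_1^{\sum_c \# I_c} \le C_1^N e^{\gamma n}$.
Thus $\chi_*(f) \ge \chi - \gamma$, and the proof is complete.
\end{proof}

\section{Estimates for one iterate}
\label{s:one step}
The following lemma says that the image of $B(x,r)$ has size~$\theta(x,r)$, up to a factor~$a(x)$ whose products along orbits grow slowly.
It is proved in Appendix~\ref{s:appendix}.

\begin{lemm}
\label{l:one step}
There is $A \ge 1$ such that for every $\eps \in (0,1)$ there are $\delta_1 \in (0, \delta_0)$ and $\eta \in (0, \delta_1/10)$ as follows.
For $x \in J$ and $r > 0$ put
\begin{align*}
\theta(x,r) & := r \max \{ d(x), r \}^{\ell_c - 1}, & a(x) & := A, & & \text{if } x \in B(c, \delta_1),\ c \in \cC; \\
\theta(x,r) & := r |Df(x)|, & a(x) & := e^{\eps/2}, & & \text{if } d(x) \ge \delta_1.
\end{align*}
Then for all $x \in J$, $n \ge 1$ and $r \in (0, \eta]$ we have:
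\begin{enumerate}[1.]
\item $\prod_{j<n} a(x_j) \le A^N e^{\eps n}$.
\item $|Df| \le a(x) \theta(x,r)/r$ on the closure of $B(x,r)$, and
$$ f(B(x,r)) \subset B(f(x), a(x) \theta(x,r)). $$
If $d(x) < \delta_1$, then this inclusion also holds with $B(x,5r)$ on the left.
\item If $r \le d(x)$, then $\theta(x,r) \le a(x) r |Df(x)|$.
\item If~$E$ is a connected set containing~$x$ and $f(E) \subset B(f(x), \theta(x,r)/a(x))$, then $E \subset B(x,r)$.
\end{enumerate}
\end{lemm}

The function $\theta(x, \cdot)$ is a homeomorphism of $(0, +\infty)$, and for $t \ge 1$,
\begin{equation}
\label{e:scaling}
t \theta(x,r) \le \theta(x, tr) \le t^{\ell} \theta(x,r).
\end{equation}
The first inequality is an equality if $tr \le d(x)$.
If $x \in B(c, \delta_1)$ and $r \ge d(x)$, then $\theta(x,r) = r^{\ell_c}$.
When~$f$ is rational, it maps each pull-back of a ball onto that ball.
So in this case part~4 shows that every point of $B(f(x), \theta(x,r)/a(x))$ has a preimage in~$B(x,r)$.

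\section{Proof of the Main Lemma}
\label{s:main lemma}
We first estimate a single piece, for a given value of~$\eps$.
At a stage of level $\tau > T_\eta$ we have $2\rho_c < \eta$ for every~$c$.
To a piece $(y,q)$ from~$c$ to~$c'$ we associate radii $r_0, \ldots, r_q$, defined backward by
$$ r_q := \rho_{c'} \quad \text{and} \quad a(y_j) \theta(y_j, r_j) = r_{j+1}. $$

\begin{lemm}
\label{l:piece}
Suppose $\tau > T_\eta$.
Then for $0 \le j \le q$ we have $r_j \le \eta$ and $T(B(y_j, r_j)) \ge \tau + q - j$.
For $1 \le j < q$ we have $r_j < d(y_j)$.
Moreover,
\begin{equation}
\label{e:piece}
r_1 \le A \rho_c^{\ell_c} \quad \text{and} \quad \rho_{c'} \le A^{2N} e^{2\eps q} |Df^{q-1}(y_1)| \, r_1.
\end{equation}
\end{lemm}
\begin{proof}
The first assertion holds for $j = q$, because $B(y_q, r_q) \subset B(c', 2\rho_{c'})$.
Suppose it holds for $j+1$.
By part~2 of Lemma~\ref{l:one step}, $f$ maps $B(y_j, \min \{ r_j, \eta \})$ into $B(y_{j+1}, r_{j+1})$.
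By~(E1) the first of these balls has escape time at least $\tau + q - j > T_\eta$.
So $r_j < \eta$, and the assertion holds for~$j$.

Suppose $j < q$ and $y_j \in B(c'', \delta_1)$ for some $c'' \in \cC$.
We claim that
$$ r_j < \max \{ d(y_j), \rho_{c''} \}. $$
Otherwise $B(c'', 4\rho_{c''})$ is contained in $B(y_j, 5r_j)$, which~$f$ maps into $B(y_{j+1}, r_{j+1})$.
Then $T(B(c'', 4\rho_{c''})) > \tau$, contrary to~\eqref{e:stage}.

For $j = 0$ the claim gives $r_0 < \rho_c$, and hence the first inequality in~\eqref{e:piece}.
For $1 \le j < q$ it gives $r_j < d(y_j)$, because $y_j \notin V$.
This last inequality is obvious when $d(y_j) \ge \delta_1$.
The second inequality in~\eqref{e:piece} now follows from parts~1 and~3 of Lemma~\ref{l:one step}.
\end{proof}

\begin{proof}[Proof of the Main Lemma]
Consider a cycle of length~$p$ and weight~$w$ at a stage of level~$\tau$.
Denote its pieces by $(y^i, q_i)$ and their weights by~$w_i$.
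There are at most~$N$ of them.
In each case below, $\eps$ is chosen after all the other constants, and then~$\tau$ is taken large.

\partn{1}
Put $\overline{\rho} := \max_c \rho_c$.
The jumps between consecutive pieces have size at most $2\overline{\rho}$, so the point $f^p(y^1)$ is in $B(c_1, 3N \Lambda^p \overline{\rho})$.
By Lemma~\ref{l:returns} there is $b' > 0$, independent of~$\eps$, such that
\begin{equation}
\label{e:length}
p \ge b' \ln (1/\overline{\rho}).
\end{equation}
In particular, $p \to +\infty$ as $\tau \to + \infty$.
Put $K := A^{2N+1}$ and $u_i := w_i \rho_{c_i}/\rho_{c_{i+1}}$.
By~\eqref{e:piece},
\begin{equation}
\label{e:telescope}
u_i \ge K^{-1} e^{-2\eps q_i} \quad \text{and} \quad w = \prod_i u_i \ge K^{-N} e^{-2\eps p}.
\end{equation}
Taking $\eps < |\chi|/2$ proves case~(i).

\partn{2}
From now on $\chiinf(f) > 0$.
By~(E4) and Lemma~\ref{l:piece}, we have $\rho_c \le C e^{-\chi_1 \tau}$, and the radii of the $i$-th piece satisfy
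\begin{equation}
\label{e:small radii}
r_j \le C e^{-\chi_1(\tau + q_i - j)}.
\end{equation}
By~\eqref{e:length}, for large~$\tau$ we have $p \ge \beta \tau$, where $\beta := b' \chi_1/2$.

Combining~\eqref{e:small radii} for $j = 1$ with~\eqref{e:radius lower} and~\eqref{e:piece}, for large~$\tau$ we get
$$ w \ge \Lambda^{-2N\ell\tau} e^{(\chi_1 - 2\eps) p}. $$
Put $\chi' := \chi$ in case~(ii), and $\chi' := \chi_1/2$ in case~(iii).
Put $\Gamma := 4N\ell \ln \Lambda/(\chi_1 - \chi')$, and require $4\eps \le \chi_1 - \chi'$.
Then $w \ge e^{\chi' p}$ whenever $p \ge \Gamma \tau$.
So we may assume that
$$ \beta \tau \le p \le \Gamma \tau. $$

Call an index $1 \le j < q$ of a piece $(y,q)$ \emph{deep} if $d(y_j) < e^{-\chi_1 \tau/2}$.
By~\eqref{e:visits}, each piece has at most~$\nu$ deep indices, for an integer~$\nu$ that depends neither on~$\eps$ nor on~$\tau$.
By~\eqref{e:small radii}, the following holds for large~$\tau$ and all $1 \le s \le e^{\chi_1 \tau/4}$:
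\begin{equation}
\label{e:room}
s \rho_c \le \eta, \quad s r_j \le \eta, \quad \text{and} \quad s r_j \le d(y_j) \text{ if $1 \le j < q$ is not deep}.
\end{equation}

\partn{3}
To prove case~(ii), we construct an invariant set that follows the cycle.
Let $\sigma \in (0, \chi_1/8)$ be small, require $\eps \le \sigma/(3\Gamma)$, and put $t := e^{\sigma \tau}$.
For large~$\tau$ we have $t \ge 2AK e^{2\eps p}$.
For a piece $(y,q)$ from~$c$ to~$c'$ put
$$ R_0 := t \rho_c \quad \text{and} \quad R_j := 2t r_j \prod_{k = j}^{q-1} a(y_k)^2 \text{ for } 1 \le j \le q. $$
For $j \ge 1$ we have $r_j \le R_j \le t^2 r_j$.
So all these radii are at most~$\eta$, by~\eqref{e:room}.

We have $R_{j+1} \le \theta(y_j, R_j)/a(y_j)$ for $0 \le j < q$.
For $j \ge 1$ this follows from~\eqref{e:scaling}.
For $j = 0$ it follows from~\eqref{e:piece}, which gives
$$ R_1 \le 2tK e^{2\eps p} \rho_c^{\ell_c} \le t^2 \rho_c^{\ell_c}/A \le \theta(y_0, R_0)/A. $$
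Thus each point of $B(y_{j+1}, R_{j+1})$ has a preimage in $B(y_j, R_j)$.
Moreover, the last ball $B(y_q, 2t\rho_{c'})$ of each piece contains the first ball of the next piece.

Arrange the balls $B(y_j, R_j)$, $0 \le j < q$, of the successive pieces into a sequence $(B_k)_{k \ge 0}$ of period~$p$.
Pulling~$y^1$ back around the cycle any number of times, we see that the compact set
$$ Y := \{ z \in J : f^k(z) \in \overline{B_k} \text{ for every } k \ge 0 \} $$
is nonempty.
It satisfies $f^p(Y) \subset Y$.

By Lemma~\ref{l:one step}, \eqref{e:scaling} and~\eqref{e:room}, on the closure of $B(y_j, R_j)$ we have
$$ |Df| \le
\begin{cases}
A t^{\ell} \rho_c^{\ell_c - 1} & \text{if } j = 0, \\
a(y_j)^2 t^{2\ell} |Df(y_j)| & \text{if $j$ is deep}, \\
a(y_j)^2 |Df(y_j)| & \text{otherwise}.
\end{cases} $$
Hence $|Df^p| \le w t^{\nu'}$ on~$Y$, where $\nu' := 2\ell N(\nu + 2)$.
Averaging a probability measure on~$Y$ that is invariant by~$f^p$, we obtain an invariant measure on~$J$.
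Therefore
$$ \chiinf(f) \le \frac1p \ln (w t^{\nu'}) \le \frac1p \ln w + \frac{\sigma \nu'}{\beta}. $$
For small~$\sigma$ this gives $w \ge e^{\chi p}$.

\partn{4}
In case~(iii) preimages may not exist, so we iterate forward.
Fix an integer $k > 2 \ln \Lambda/(\beta \chi_1)$, put $D := 2(\ell+1)\ell^{\nu}$, and let $\chi \in (0, \chi_1/8)$ satisfy
$$ 6 \chi \Gamma D^{Nk} \le \chi_1/4. $$
Take $\eps := \chi$, and suppose by contradiction that $w < e^{\chi p}$.
By~\eqref{e:telescope} we have $u_i \le K^N e^{3\chi p}$ for every~$i$.
Put $t_0 := e^{6\chi p}$.
By the second inequality in~\eqref{e:piece}, for large~$\tau$ we have $t_0 \ge 2$, and each piece $(y,q)$ of the cycle, say from~$c$ to~$c'$, satisfies
$$ A \rho_c^{\ell_c} \le t_0 r_1. $$

Let $t \ge t_0$ satisfy $t^D \le e^{\chi_1 \tau/4}$.
Then~$f$ maps $B(y_0, t\rho_c)$ into $B(y_1, t^{\ell+1} r_1)$.
For $1 \le j < q$ and $1 \le s \le t^D$, by~\eqref{e:scaling} and~\eqref{e:room} it maps $B(y_j, s r_j)$ into $B(y_{j+1}, s' r_{j+1})$, where $s' = s^{\ell}$ if~$j$ is deep and $s' = s$ otherwise.
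Taking into account the jump to the next piece, we conclude that
$$ f^{q_i}(B(y^i, t \rho_{c_i})) \subset B(y^{i+1}, t^D \rho_{c_{i+1}}), $$
and that all the intermediate images lie in balls of radius~$\eta$.

Since $t_0^{D^{Nk}} \le e^{\chi_1 \tau/4}$, we can go around the cycle~$k$ times starting with $t = t_0$.
So $T(B(y^1, \rho_{c_1})) \ge kp \ge k\beta\tau$, and~(E4) gives $\rho_{c_1} \le C \Lambda^{-2\tau}$.
For large~$\tau$ this contradicts~\eqref{e:radius lower}.
\end{proof}

\section{Chains of balls}
\label{s:chains}
Put $L := \prod_{c \in \cC} \ell_c$.
The following estimate holds for every one-dimensional map.
It is important that the exponent~$L$ does not depend on~$\eps$.

\begin{prop}
\label{p:chains}
For every $\eps \in (0,1)$ there is $\kappa_0 > 0$ with the following property.
If $x \in J$ and $r_0, \ldots, r_m \in (0, \eta]$ satisfy $r_{j+1} \ge a(x_j) \theta(x_j, r_j)$ for $0 \le j < m$, then $r_m \ge \kappa_0 r_0^L$.
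\end{prop}
\begin{proof}
Say that a pair $(z,s) \in J \times (0, \eta]$ is \emph{critical at $c \in \cC$} if $\dist(z,c) \le s$.
Put $\hB(z,s) := B(c, 2s)$ in that case, and $\hB(z,s) := B(z,s)$ if the pair is not critical.

A \emph{chain} is a sequence of pairs $(z_i, s_i)_{i=0}^{k}$ such that for each $i < k$:
\begin{itemize}
\item $s_{i+1} \ge a(z_i) \theta(z_i, s_i)$;
\item either $z_{i+1} = f(z_i)$, or both $z_{i+1}$ and $f(z_i)$ are at distance at most~$s_{i+1}$ from the same point of~$\cC$.
\end{itemize}
By part~2 of Lemma~\ref{l:one step}, $f$ maps $\hB(z_i, s_i)$ into $\hB(z_{i+1}, s_{i+1})$.
So the escape times of these balls are strictly decreasing.
In particular, if the terms $i < i'$ are critical at the same point, then $s_i < s_{i'}$.
In that case, deleting the terms $i, \ldots, i'-1$ leaves a chain.

Consider the chains with $k \le m$, with $s_0 \ge r_0$, and with all the~$z_i$ in $\{x_0, \ldots, x_m\}$.
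They form a compact set that contains the given sequence.
Choose one that maximizes $s_0^L/s_k$.
Among those, choose one with the largest~$s_0$, and among those a shortest one.
By the previous paragraph, no two of its terms are critical at the same point.

Suppose that $s_i < \eta$ for every~$i$.
Let~$L_i$ be the product of the orders of the points at which the terms before the $i$-th one are critical, so that $L_0 = 1$ and $L_k \le L$.
For $t > 1$ close to~$1$, the pairs $(z_i, t^{L_i} s_i)$ form a chain, by the remarks following~\eqref{e:scaling}.
This change increases~$s_0$ and does not decrease $s_0^L/s_k$, contrary to our choice.

So $s_i = \eta$ for some~$i$.
Then $T(\hB(z_k, s_k)) \le T_\eta$, and~(E3) gives $s_k \ge \kappa_0 := \delta_0 \Lambda^{-T_\eta}/4$.
Thus $r_0^L/r_m \le s_0^L/s_k \le 1/\kappa_0$.
\end{proof}

\section{Proof of Theorem~\ref{t:characterization} and Corollary~\ref{c:real complex}}
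\label{s:characterization}
In Theorem~\ref{t:characterization}, the implication $1 \Rightarrow 2$ follows from Theorem~\ref{t:reduced}, and $2 \Rightarrow 3$ is immediate.
To prove $3 \Rightarrow 1$, we first show that connected sets containing a critical point grow at a definite rate.

\begin{lemm}
\label{l:critical shrinking}
Under property~3 of Theorem~\ref{t:characterization}, there are $\eta > 0$ and $\kappa > 0$ as follows.
If~$E$ is a connected set containing a point $c \in \cC$, and $f^j(E) \subset B(f^j(c), \eta)$ for $0 \le j \le m$, then $\diam E \le C e^{-\kappa m}$.
\end{lemm}
\begin{proof}
Let~$M$ and~$\chi$ be given by property~3, with $\chi < 1$.
Put $H := 1 + ML\ell$ and $\eps := \chi/(4H)$, and let~$\eta$ be given by Lemma~\ref{l:one step}.
We may assume that~$m$ is large and that~$E$ is not a point.
Put
$$ x_j := f^j(c), \quad s_0 := \tfrac12 \sup_{z \in E} \dist(z,c), \quad s_{j+1} := \theta(x_j, s_j)/a(x_j). $$
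By induction and part~4 of Lemma~\ref{l:one step}, for $j \le m$ the set $f^j(E)$ is not contained in $B(x_j, s_j)$, and hence $s_j < \eta$.

By~\eqref{e:scaling}, the radii $r_j := s_j \prod_{i=j}^{m-1} a(x_i)^{-2}$ satisfy the hypothesis of Proposition~\ref{p:chains}.
Put $r := s_0 A^{-2N} e^{-2\eps m}$, so that $r \le r_0$.
The proposition gives $s_j \ge r_j \ge \kappa_0 r^L$ for every $j \le m$.

The ratio $s_{j+1}/s_j$ is at least $|Df(x_j)|/a(x_j)^2$, and it is also at least $s_j^{\ell - 1}/C$.
Use the second bound at the~$M$ indices discarded in property~3, and the first bound at the others.
We obtain
$$ 1 \ge s_m \ge C^{-1} e^{\chi m} r^H. $$
So $\diam E \le 4 s_0 \le C e^{-\kappa m}$, with $\kappa := \chi/(2H)$.
\end{proof}

\begin{proof}[Proof of $3 \Rightarrow 1$ in Theorem~\ref{t:characterization}]
By~\cite[Main Theorem]{PRS03} and~\cite[Corollary~A]{Riv20}, it is enough to verify the TCE condition.
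That is, we must find $\delta > 0$ and~$M'$ such that, for every $x \in J$ and $n \ge 1$, at least half of the integers $m \in \{1, \ldots, n\}$ have the following property: there are at most~$M'$ values of $k \in \{1, \ldots, m\}$ for which the pull-back of $B(x_m, \delta)$ by~$f^k$ containing~$x_{m-k}$ contains a critical point.

\partn{1}
Put $\kappa' := \kappa/(2\ell)$ and $h_j := \max \{ 0, \ln (1/d(x_j)) \}/\kappa'$.
By Theorem~\ref{t:reduced} and~\eqref{e:nonflat} there is~$Q$ such that, after omitting at most~$N$ terms, $\sum_{j<n} h_j \le Qn$.
Hence
$$ \sum_{m=1}^n \# \{ 0 \le j < m : m - j \le h_j \} \le (Q+N) n. $$
Call~$m$ \emph{good} if the corresponding summand is at most $M' := 2(Q+N)$.
At least half of the integers $1, \ldots, n$ are good.

Fix a good~$m$, and put $\delta_k := \delta (1 + 1/(k+1))$.
For $0 \le k \le m$, let~$W_k$ be the pull-back of $B(x_m, \delta_k)$ by~$f^k$ containing~$x_{m-k}$.
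We prove the following for $k \ge 1$, provided~$\delta$ is small independently of~$x$ and~$m$:
\begin{equation}
\label{e:claim}
\text{if $W_k$ contains a critical point, then this point is in~$\cC$ and } \diam W_k \le e^{-\kappa' k}.
\end{equation}
The conclusion of~\eqref{e:claim} implies $k \le h_{m-k}$, which holds for at most~$M'$ values of~$k$.
So~\eqref{e:claim} yields the TCE condition.

In the rational case there are no parabolic cycles, so the classification of Fatou components shows that the orbits of the critical points in the Fatou set stay at a positive distance from~$J$.
Thus, for small~$\delta$, every critical point in~$W_k$ is in~$\cC$.
In the interval case all the critical points are in~$\cC$.
In both cases, given~$k_0$, we can take~$\delta$ so small that for $k \le k_0$ the set~$W_k$ is simply connected and has diameter at most~$e^{-\kappa' k_0}$.
We choose~$k_0$ large, independently of~$\delta$, and it remains to consider $k > k_0$.

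\partn{2}
Suppose~$f$ is an interval map.
Intervals of length~$\eta$ cover the whole interval after a bounded number of iterates, and no iterate of~$f$ collapses an interval.
So for small~$\delta$ all the pull-backs of balls of radius~$2\delta$ have length less than~$\eta$.
Then~\eqref{e:claim} follows from Lemma~\ref{l:critical shrinking} with $E = W_k$.

\partn{3}
Suppose~$f$ is rational.
We prove by induction that~\eqref{e:claim} holds and that~$W_k$ is simply connected.
Note that $f(W_k) \subset W_{k-1}$.
The set $f(W_k)$ is a component of the preimage of a smaller disk under the proper map $f^{k-1} : W_{k-1} \to B(x_m, \delta_{k-1})$, so it is simply connected by the maximum principle.
If~$W_k$ contains no critical point, then~$f$ is univalent on it and we are done.

Suppose~$W_k$ contains $c \in \cC$, and put $v := f(c)$.
By induction, at most~$M'$ of the sets $W_1, \ldots, W_{k-1}$ contain a critical point, and those that do are small.
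So~$f^{k-1}$ has degree at most $D := \ell^{M'}$ on~$W_{k-1}$.
After uniformizing its domain and its range, this map is a Blaschke product, whose modulus on $f(W_k)$ is less than $1 - s$ for some $s \ge 1/(Ck^2)$.
At each point of $f(W_k)$, one of the factors of this product has modulus less than $1 - s/D$.
So $f(W_k)$ is covered by~$D$ hyperbolic disks of radius $\ln(2D/s)$.
Being connected, it has hyperbolic diameter at most $C \ln k$ in~$W_{k-1}$.

Fix two distinct periodic orbits of period at least~$3$.
For small~$\delta$, one of them is disjoint from $B(x_m, 2\delta)$, and hence from all the~$W_j$.
So Koebe's theorem applies in~$W_{k-1}$ with uniform constants.
With $\varrho := \dist(v, \partial W_{k-1})$, it gives
$$ \diam f(W_k) \le k^{C} \varrho. $$
On $B(v, \varrho)$ the maps~$f^j$, $0 \le j < k$, omit this periodic orbit.
By Montel's theorem there is a constant $s_0 \in (0,1)$ such that the pull-back~$E$ of $B(v, s_0 \varrho)$ by~$f$ containing~$c$ satisfies the hypothesis of Lemma~\ref{l:critical shrinking} up to time~$k$.
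Hence $\varrho \le C e^{-\kappa k}$.
Since~$k_0$ is large,
$$ \diam W_k \le C \left( k^C e^{-\kappa k} \right)^{1/\ell} \le e^{-\kappa' k}. $$
The local normal form at~$c$ then shows that~$W_k$ is simply connected.
This completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:real complex}]
By exactness, the iterates of~$R$ are not equicontinuous at any point of~$J(f)$.
So $J(f) \subset J(R)$ and $\chiinf(R) \le \chiinf(f)$.
Conversely, suppose $\chiinf(f) > 0$.
By Theorem~\ref{t:reduced}, the reduced derivative of~$f$ grows exponentially along the orbit of each critical point of~$R$ in~$J(R)$.
It is a product over a bounded number of blocks of consecutive times, so passing to the spherical metric changes it by a bounded factor.
Thus~$R$ has property~3 of Theorem~\ref{t:characterization}, and $\chiinf(R) > 0$.
\end{proof}

\section{Proof of Theorem~\ref{t:almost every} and Proposition~\ref{p:minus infinity}}
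\label{s:exponents}
Theorem~\ref{t:almost every} follows from~\eqref{e:main} once we know that typical orbits approach~$\cC$ slowly.

\begin{lemm}
\label{l:area}
Let~$f$ be rational, and let $c \in \cC$ and $\alpha > 0$.
Then the area of $Y_n := J \cap f^{-n}(B(c, e^{-\alpha n}))$ decreases exponentially with~$n$.
\end{lemm}
\begin{proof}
Put $\rho := e^{-\alpha n}$, and for $x \in Y_n$ call an index $0 \le j < n$ \emph{deep} if $d(x_j) < \rho^{1/(4L)}$.
By~\eqref{e:visits}, the number of deep indices is bounded by an integer~$\nu$ independent of~$x$ and~$n$.
Fix $\eps < \min \{ 1, \alpha \ell^{-\nu}/6 \}$, and let~$n$ be large.

Define $r_n := \rho^{1/2}$ and $a(x_j) \theta(x_j, r_j) = r_{j+1}$.
Since $T(B(x_n, r_n)) > T_\eta$, the first paragraph of the proof of Lemma~\ref{l:piece} shows that $r_j \le \eta$ for every~$j$.
Proposition~\ref{p:chains} then gives $r_j \le \rho^{1/(3L)}$.
Put
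$$ E_j := f^j(Y_n \cap B(x, r_0)) \subset B(x_j, r_j) \quad \text{and} \quad \mu_j := \area(E_j)/(4r_j^2) \le 1. $$

If~$j$ is not deep, then $r_j/d(x_j) \le \rho^{1/(12L)}$.
So on $B(x_j, r_j)$ the map~$f$ is injective and $|Df| \ge |Df(x_j)|/a(x_j)$.
By part~3 of Lemma~\ref{l:one step} we get $\mu_{j+1} \ge a(x_j)^{-6} \mu_j$.

If~$j$ is deep, then at least half of the area of~$E_j$ lies at distance at least $\mu_j^{1/2} \max \{ d(x_j), r_j \}/C$ from~$\cC$.
As~$f$ is at most $\ell$-to-one on $B(x_j, r_j)$, by~\eqref{e:nonflat} we get $\mu_{j+1} \ge \mu_j^{\ell}/C$.

Since $E_n \subset B(c, \rho)$, we have $\mu_n \le \rho$.
Therefore
$$ \mu_0 \le C \exp \left( (6\eps - \alpha \ell^{-\nu}) n \right). $$
By Besicovitch's theorem, $Y_n$ is covered with bounded overlap by some of the balls $B(x, r_0)$.
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:almost every}]
By Lemma~\ref{l:area} and the Borel-Cantelli lemma, almost every $x \in J$ is not precritical and satisfies $\frac1n \ln \dist(x_n, c) \to 0$ for each $c \in \cC$.
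The first assertion then follows from~\eqref{e:main}.
If~$J$ is not the whole sphere, then $\limsup \frac1n \ln |Df^n(x)| \le 0$ for almost every $x \in J$, see~\cite[\S3]{LPS16} and~\cite[\S5]{Prz18}.
This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:minus infinity}]
Consider the polynomials $f(z) = z^3 - 3u^2 z + v$ with $u \neq 0$.
Their critical points are $c_0 = u$ and $c_1 = -u$.
In this proof distances are Euclidean.
Let~$\cM$ be the set of parameters for which both critical points are mapped into repelling cycles.
It contains the parameter of $z^3 - 3z$.
Let~$X$ be the closure of~$\cM$ in $\{u \neq 0\}$, which is a Baire space.

\partn{1}
Fix $i \in \{0,1\}$ and $k \ge 1$.
We claim that each $\lambda_0 \in \cM$ is a limit of parameters in~$\cM$ for which $f^m(c_i) = c_{1-i}$ for some $m \ge k$.

The relation that makes~$c_{1-i}$ preperiodic persists on a non-constant holomorphic disk of parameters centered at~$\lambda_0$, and near~$\lambda_0$ its cycle remains repelling.
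On this disk, the functions $f^m(c_i)$ do not form a normal family near~$\lambda_0$.
Otherwise~$c_i$, which is mapped to a repelling cycle at~$\lambda_0$, would remain preperiodic on the disk.
This is impossible: two given preperiodicity relations define an algebraic subset of the compact connectedness locus~\cite{BH88}, hence a finite set.

Every point has a non-critical preimage, because the degree is~$3$ and the critical points are simple.
So at~$\lambda_0$ the point~$c_{1-i}$ has a backward orbit free of critical points.
Its $k$-th and $(k+1)$-th points are distinct and move holomorphically.
By Montel's theorem, the orbit of~$c_i$ hits one of them at parameters of the disk arbitrarily close to~$\lambda_0$.
This proves the claim.

\partn{2}
By the claim and Baire's theorem, there is a polynomial~$f$ in~$X$ such that, for both values of~$i$,
$$ |f^m(c_i) - c_{1-i}| < \exp(-4^m) \text{ for infinitely many } m. $$
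Being in~$X$, it has bounded critical orbits and no attracting cycle in~$\C$.
If~$c_i$ were in the Fatou set, then its $\omega$-limit set would lie in a parabolic cycle or in a cycle of Siegel disks, and it could not contain~$c_{1-i}$.
So both critical points are in~$J$.

Extend the notation by $c_{k+2} := c_k$.
Choose inductively integers~$m_k$, for $k \ge 1$, such that $|f^{m_k}(c_k) - c_{k+1}| < \exp(-4^{m_k})$ and such that the numbers
$$ t_k := m_1 + \cdots + m_{k-1} \quad \text{and} \quad \varrho_k := 2 \exp(-(4/3)^{m_k}) $$
satisfy $m_k \ge t_k$ and $\varrho_{k+1} \le \exp(-4^{m_k})$.
Let~$D_k$ be the closed disk of center~$c_k$ and radius~$\varrho_k$.

The polynomial~$f^{m_k}$ is monic of degree~$3^{m_k}$.
So each point~$w$ has a preimage by~$f^{m_k}$ at distance at most $|f^{m_k}(c_k) - w|^{3^{-m_k}}$ from~$c_k$.
In particular, each point of~$D_{k+1}$ has a preimage in~$D_k$.
By compactness there is $x \in J$ such that $f^{t_k}(x) \in D_k$ for every~$k$.

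For $t_k < n \le t_{k+1}$ we have $n \le 2m_k$ and $|Df^n(x)| \le C \Lambda^n \varrho_k$.
Hence $\frac1n \ln |Df^n(x)| \to -\infty$.
Finally, suppose that the orbit of~$x$ contains a critical point~$c$.
Then for every large~$k$ with $c_k = c$, the point~$c$ returns to~$D_k$ in at most $t_k \le m_k$ iterates.
This contradicts Lemma~\ref{l:returns}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{l:one step}}
\label{s:appendix}
We first treat the points near~$\cC$, in order to choose~$A$ independently of~$\eps$.
Let $x \in B(c, \delta_0)$ and $r \le \delta_0$.
Parts~2 and~3 follow from~\eqref{e:nonflat} if~$A$ is large.
For part~4, let~$E$ be a connected set that contains~$x$ and is not contained in $B(x,r)$.
It is enough to find a point of~$f(E)$ at distance at least $\theta(x,r)/C$ from~$f(x)$.

If~$f$ is an interval map, then~$E$ contains an interval of length~$r$ with endpoint~$x$.
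This interval contains one of length~$r/4$ whose distance from~$c$ is at least $\max \{ d(x), r \}/4$.
By~\eqref{e:nonflat}, the image of the latter has length at least $\theta(x,r)/C$.

Suppose~$f$ is rational.
Let $x^{(1)} = x, \ldots, x^{(\ell_c)}$ be the preimages of~$f(x)$ near~$c$, counted with multiplicity.
By the local normal form, $\dist(f(y), f(x))$ is comparable to $\prod_i \dist(y, x^{(i)})$ for $y \in B(x,r)$, and $\dist(x, x^{(i)})$ is comparable to~$d(x)$ for $i \ge 2$.
Choose $r' \in [r/2, r)$ that differs by at least $r/(4\ell)$ from each of the distances $\dist(x, x^{(i)})$, $i \ge 2$.
The set~$E$ contains a point~$y$ with $\dist(y,x) = r'$.
For $i \ge 2$ this point satisfies $\dist(y, x^{(i)}) \ge \max \{ d(x), r \}/C$.
So $\dist(f(y), f(x)) \ge \theta(x,r)/C$, as required.

Now let~$\eps$ be given, and choose~$\delta_1$ so small that $N \ln A \le \frac{\eps}{2} b \ln(1/\delta_1)$.
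Part~1 then follows from~\eqref{e:visits}.
The compact set $\{ x \in J : d(x) \ge \delta_1 \}$ contains no critical point.
So, if~$\eta$ is small, then for every~$x$ in this set the map~$f$ multiplies distances in $B(x, 2\eta)$ by a factor between $e^{-\eps/2} |Df(x)|$ and $e^{\eps/2} |Df(x)|$.
This gives parts~2, 3 and~4 at these points. \qed

\end{document}
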